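\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rems}{Remark}
\numberwithin{equation}{thm}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\cid}{cid}
\DeclareMathOperator{\edim}{edim}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Abar}{\overline A}
\newcommand{\tw}{\otimes^{\tau}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Curvature, codimension, and cohomological support}
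\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a local ring with residue field $k$, and let $R=Q/I$, where $I$ has finite projective dimension and grade $c$. We prove that a composite of $c+1$ maps, each zero on $\Tor^R(k,-)$, is zero on $\Tor^Q(k,-)$. The proof combines the curved bar construction of a resolution of $R$ with a big Cohen--Macaulay module. We deduce that, over any local ring, every component of a cohomological support variety has dimension at least the complete intersection defect. Hence complete intersections are the only local rings over which every conical variety is a support, as conjectured by Briggs, Grifo, and Pollitz. We also deduce that the regularity of a commutative Koszul algebra is at most its codimension.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $Q$ be a regular local ring with residue field $k$, and let $R=Q/I$. Two integers measure the distance from $Q$ to $R$,
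\[
\height I\leq \pd_Q R,
\]
and they agree exactly when $R$ is Cohen--Macaulay. The height is at most the number of generators of $I$, while the projective dimension is unbounded already for ideals with three generators; see \cite{Bru76}. Homological estimates tend to involve the larger number, because they pass through the derived fibre $k\otimes^{\mathbf L}_QR$, whose homology extends to degree $\pd_QR$. This paper gives a method for replacing it by the smaller one.

A $Q$-free algebra resolution $A$ of $R$ has a unit but, unless $I=0$, no augmentation. Positselski \cite{Pos11} showed that the bar construction of such an algebra carries a curvature that records the missing augmentation. Burke \cite{Bur18} established this, together with the description of modules as cofree curved comodules, over an arbitrary commutative base ring. For the resolution $A$, the values of the curvature generate $I$. So one does not have to go all the way to $k$ to obtain an augmented algebra. In the sequence
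\[
A\longrightarrow R\otimes_QA\longrightarrow k\otimes_QA,
\]
the curvature has vanished by the middle term. There we may take coefficients in any $R$-module $B$, and for a suitable big Cohen--Macaulay module the homology of $B\otimes_QA$ stops in degree $c=\height I$. We filter $B\otimes_QA$ by its truncations, pair the filtration with curved comodules, and only afterwards pass to $k$. The outcome is a nilpotence theorem. For composable maps $\varphi_1,\dots,\varphi_{c+1}$ of bounded below complexes of $R$-modules,
\[
\Tor^R(k,\varphi_j)=0\ \text{ for all } j
\quad\Longrightarrow\quad
\Tor^Q(k,\varphi_{c+1}\cdots\varphi_1)=0.
\]
We prove this for every local ring $Q$ and every ideal $I$ of finite projective dimension, with $c=\grade I$ (Theorem \ref{thm:nil} and Corollary \ref{cor:nil}).

Our main application is to cohomological support varieties. These were introduced in commutative algebra by Avramov \cite{Avr89}, and extended to all local rings by Jorgensen \cite{Jor02} and Pollitz \cite{Pol19,Pol21}. Suppose the presentation $R=Q/I$ is minimal and $I$ is minimally generated by $n$ elements. A complex $M$ with finitely generated homology then has a support $V_R(M)$, a cone in affine $n$-space that records the hypersurfaces $Q/(f)$, with $f\in I$, over which $M$ has infinite projective dimension. The realizability problem asks for which rings every cone is a support. Complete intersections have this property, by work of Bergh \cite{Ber07} and of Avramov and Iyengar \cite{AI07}. Briggs, Grifo, and Pollitz conjectured that no other ring has it; see \cite{BGP25}. We prove the conjecture by showing that, whenever $H(M)\neq0$,
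\[
\dim V_R(M)\geq n-\height I .
\]
The right side is the complete intersection defect of $R$. The inequality holds for each irreducible component, and it is sharp for all $n\geq\height I\geq1$ (Theorem \ref{thm:support} and Example \ref{ex:support}).

The closest earlier results are those of Briggs, Grifo, and Pollitz, who proved the displayed inequality for Cohen--Macaulay rings \cite[Corollary 2.8]{BGP24} and for rings defined by monomials in a regular sequence \cite{BGP25}. Before that, Pollitz had shown that $R$ is a complete intersection if $R$ itself \cite[Theorem 3.3.2]{Pol19}, or any finitely generated module \cite[Theorem 6.1.6]{Pol21}, has support $\{0\}$. Our theorem has no hypothesis on the ring and applies to all complexes with finitely generated homology.

A second application concerns a Koszul algebra $R=Q/I$, where $Q$ is a polynomial ring over a field. We prove in Theorem \ref{thm:koszul} that
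\[
\reg_QR\leq\height I .
\]
The inequality $\reg_QR\leq\pd_QR$ is known, see \cite{ACI10}, and this covers the Cohen--Macaulay case. The case of a quadratic Gr\"obner basis follows by polarization from the bound of H\`a and Van Tuyl for edge ideals \cite{HVT08}. To our knowledge the general case was open; we recall the question from the work of Mantero and Mastroeni on ideals of four quadrics \cite{MM21}. In particular, a Koszul algebra defined by $g$ quadrics has regularity at most $g$. This would also follow from a positive answer to the question in \cite{ACI10} of whether $\pd_QR\leq g$, which we do not settle. Finally, we show that in the Koszul homology of a local ring of codimension $c$, every product of $c+1$ classes of positive degree is zero. For classes of degree one, over a ring containing a field, this is a theorem of Bruns \cite{Bru93}.

Several ingredients are borrowed. Tensoring a finite free resolution with a big Cohen--Macaulay module over a quotient ring goes back to Evans and Griffith \cite{EG81}, and underlies the theorem of Bruns. Resolutions over $R$ built from bar constructions over $Q$ are due to Iyengar \cite{Iye97} and Burke \cite{Bur15}. The last step in the proof of the nilpotence theorem is a form of Kelly's ghost lemma \cite{Kel65}, and the detection of height by iterated mapping cones follows \cite{ABIM10,BIKO10}. What we add is the filtration over the intermediate base ring $R$, through which the big Cohen--Macaulay module controls all complexes at once.

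\section{Notation and conventions}\label{sect:notation}

\begin{enumerate}
\item Rings are commutative and noetherian. We fix a local ring $(Q,\fm,k)$ and an ideal $I\subseteq\fm$, and set $R=Q/I$. Unmarked tensor products are over $Q$. Modules need not be finitely generated.

\item Differentials lower degree, and $(\Pi M)_i=M_{i-1}$. We write $|x|$ for the degree of $x$ and use the Koszul sign rule. A graded module $M$ is \emph{bounded below} if $M_i=0$ for $i\ll0$. The graded dual of a graded $k$-vector space $V$ is $V^\vee$.

\item We fix a Tate resolution $A\to R$. Thus $A$ is a non-negatively graded dg $Q$-algebra that is graded commutative, with elements of odd degree squaring to zero. Each $A_i$ is free of finite rank, $A_0=Q$, and $A\to R$ is a quasi-isomorphism. One can choose $A$ to contain the Koszul complex on any given finite generating set of $I$; see \cite[\S\S2.1, 6.1]{Avr98}. Complexes of $R$-modules are dg $A$-modules through $A\to R$.

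\item We call a dg $A$-module \emph{semifree} if it is bounded below and free as a graded $A$-module. We use the following standard facts; see \cite[\S\S1--2]{Avr98} and \cite[\S6]{FHT01}. Every bounded below dg module receives a surjective quasi-isomorphism from a semifree one. A dg module with finitely generated total homology receives a quasi-isomorphism from a semifree one that has finite rank over $Q$ in each degree. If $G$ is semifree, then morphisms out of $G$ lift along surjective quasi-isomorphisms, and $-\otimes_AG$ preserves quasi-isomorphisms. A quasi-isomorphism of semifree modules is a homotopy equivalence.

\item A \emph{balanced big Cohen--Macaulay module} over a local ring $(T,\mathfrak n)$ is a module $B$ such that $\mathfrak nB\neq B$ and every system of parameters of $T$ is a $B$-regular sequence. Every local ring has one. This is due to Hochster \cite{Hoc75} for rings containing a field, see also \cite[\S\S8.4--8.5]{BH98}, and to Andr\'e \cite{And18} in general.
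\end{enumerate}

\section{The curved bar construction of a resolution}

In this section we write out the curved bar construction of $A$, and the pairing between its comodules and dg $A$-modules. The constructions come from \cite[\S6]{Pos11} and \cite{Bur18}. We prove the properties of the pairing that we need, since the dg modules we use will not be flat over $Q$.

\subsection{Curved comodules}

Set $\Abar=A_{\geq1}$, and let $\overline\partial$ be the differential it inherits from $A/A_0$. It is zero on $A_1$ and equals $\partial$ on $A_{\geq2}$.

\begin{defn}
Let $C=\bigoplus_{p\geq0}(\Pi\Abar)^{\otimes p}$ be the tensor coalgebra, with comultiplication $\Delta$ given by deconcatenation. For a word $[a_1|\ldots|a_p]$, set $\epsilon_i=\sum_{j\leq i}(|a_j|+1)$ and
\begin{align*}
d[a_1|\ldots|a_p]={}&-\sum_{i=1}^p(-1)^{\epsilon_{i-1}}[a_1|\ldots|\overline\partial a_i|\ldots|a_p]\\
&+\sum_{i=1}^{p-1}(-1)^{\epsilon_i}[a_1|\ldots|a_ia_{i+1}|\ldots|a_p].
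\end{align*}
The \emph{curvature} $\xi\colon C\to Q$ is the map of degree $-2$ with $\xi[a]=-\partial a$ for $a\in A_1$. The triple $(C,d,\xi)$ is the \emph{curved bar construction} of $A$.
\end{defn}

The map $d$ is a coderivation, and $d^2=(\xi\otimes1-1\otimes\xi)\Delta$ and $\xi d=0$; see \cite[\S4.2]{Bur18}. The image of $\xi$ is $I$. So for a commutative $Q$-algebra $T$, the projection $T\otimes A\to T$ is an augmentation exactly when $IT=0$.

\begin{defn}
A \emph{cofree curved comodule} is a graded comodule $N=C\otimes G$, with coaction $\Delta_N=\Delta\otimes1$, together with a map $D\colon N\to N$ of degree $-1$ such that
\[
\Delta_ND=(d\otimes1+1\otimes D)\Delta_N
\qquad\text{and}\qquad
D^2=(\xi\otimes1)\Delta_N .
\]
We always assume that $G$ is a bounded below graded free $Q$-module. A \emph{morphism} is a comodule map of degree zero that commutes with $D$.
\end{defn}

By \cite[\S5.3]{Bur18}, these objects are the strictly unital $\mathrm A_\infty$-modules over $A$ with underlying module $G$, and the morphisms are the strictly unital $\mathrm A_\infty$-morphisms.

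Although $N$ is not a complex, it determines two complexes functorially. The first is $G=[\,]\otimes G$, which is the set of $y\in N$ with $\Delta_N(y)=[\,]\otimes y$. It is preserved by $D$ and by morphisms, and $D^2$ vanishes on it. The second is $R\otimes N$. Since $D^2N\subseteq IN$, this is a bounded below complex of free $R$-modules.

\begin{ex}\label{ex:dg}
A semifree dg $A$-module $G$ gives, functorially, a cofree curved comodule $N(G)=C\otimes G$. For $w=[a_1|\ldots|a_p]$, set
\[
D(w\otimes g)=dw\otimes g+(-1)^{\epsilon_p}w\otimes\partial g-(-1)^{\epsilon_{p-1}}[a_1|\ldots|a_{p-1}]\otimes a_pg,
\]
where the last term is omitted if $p=0$. The equation for $D^2$ can be checked after projecting to $G$. For $p=0,1,2$ it then expresses $\partial^2=0$, the Leibniz rule, and associativity, respectively. For $p\geq3$ both sides are zero.
\end{ex}

\subsection{Twisted tensor products}

\begin{defn}
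Let $X$ be a right dg $A$-module and $N$ a cofree curved comodule. For a homogeneous map $\alpha\colon C\to A$, let $t_\alpha$ be the composite
\[
X\otimes N\xrightarrow{1\otimes\Delta_N}X\otimes C\otimes N\xrightarrow{1\otimes\alpha\otimes1}X\otimes A\otimes N\longrightarrow X\otimes N .
\]
Let $\tau\colon C\to A$ send $[a]$ to $a$, and words of other lengths to zero. We write $X\tw N$ for $X\otimes N$ with the operator $\partial\otimes1+1\otimes D+t_\tau$.
\end{defn}

When $N=N(G)$, this is the normalized two-sided bar construction of $X$ and $G$.

\begin{lem}\label{lem:twist}
Let $N=C\otimes G$ be a cofree curved comodule.
\begin{enumerate}
\item $X\tw N$ is a complex, functorial in $X$ and $N$. As a functor of $X$ it is exact and preserves quasi-isomorphisms.
\item If $A$ acts on $X$ through $R$, then $X\tw N=X\otimes_R(R\otimes N)$ as complexes.
\item For every complex of $Q$-modules $V$, the natural map
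\[
V\otimes G\to(V\otimes A)\tw N,\qquad v\otimes g\mapsto v\otimes1\otimes[\,]\otimes g,
\]
is a quasi-isomorphism.
\item If $N=N(G)$ for a semifree dg module $G$, there is a natural isomorphism $H(k\otimes N)\cong H(k\otimes_AG)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Set $\delta=\partial\otimes1+1\otimes D$. The two equations for $D$ and the Leibniz rule on $X$ give $\delta^2=t_\xi$ and $\delta t_\tau+t_\tau\delta=t_{\partial\tau+\tau d}$. Also $t_\tau^2=t_\beta$, where $\beta[a|b]=(-1)^{|a|}ab$ and $\beta$ is zero on words of other lengths. So it suffices to see that
\[
\xi+\partial\tau+\tau d+\beta=0.
\]
On $[a]$ the left side is $\xi[a]+\partial a-\overline\partial a=0$. On $[a|b]$ it is $(-1)^{|a|+1}ab+(-1)^{|a|}ab=0$. On other words every term vanishes.

Functoriality is clear, and exactness holds because $N$ is free over $Q$. The submodules $X\otimes N_{\leq j}$ form an exhaustive filtration by subcomplexes, and they vanish for $j\ll0$. The successive quotients are direct sums of shifts of $X$. Thus $X\tw N$ is acyclic if $X$ is. Applying this to mapping cones gives the claim on quasi-isomorphisms.

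(2) The map $\tau$ takes values in $\Abar$, which annihilates $X$, so $t_\tau=0$.

(3) We have $(V\otimes A)\tw N=V\otimes(A\tw N)$, and $G\to A\tw N$ is a chain map that is split injective on graded modules. It is therefore enough to contract its cokernel $(N/G)\oplus(\Abar\otimes N)$. The differential of the cokernel has the form
\[
\begin{pmatrix}\delta'&*\\ t&\delta''\end{pmatrix},
\qquad
t([a_1|\ldots|a_p]\otimes g)=a_1\otimes[a_2|\ldots|a_p]\otimes g .
\]
The map $t$ is bijective, and $t\delta'+\delta''t=0$ because the differential squares to zero. It follows that $(y,z)\mapsto(t^{-1}z,0)$ is a contracting homotopy.

(4) The complex $A\tw N$ is a semifree left dg $A$-module. Define a morphism of dg $A$-modules $A\tw N\to G$ by sending $a\otimes[\,]\otimes g$ to $ag$, and terms with a nonempty word to zero. It is left inverse to the map in (3) for $V=Q$. So it is a quasi-isomorphism, and hence a homotopy equivalence. Now apply $k\otimes_A-$.
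\end{proof}

\section{A nilpotence theorem}

In this section we compare the reductions to $k$ of the two complexes attached to a curved comodule. Everything later in the paper is deduced from this comparison.

\begin{thm}\label{thm:nil}
Assume that $\pd_QR$ is finite, and set $c=\grade I$. Let
\[
N_0\xrightarrow{\varphi_1}N_1\xrightarrow{\varphi_2}\cdots\xrightarrow{\varphi_{c+1}}N_{c+1}
\]
be morphisms of cofree curved comodules $N_j=C\otimes G_j$. If $H(k\otimes\varphi_j)=0$ for every $j$, then the composite induces the zero map $H(k\otimes G_0)\to H(k\otimes G_{c+1})$.
\end{thm}

Two lemmas precede the proof. The first supplies the coefficients. It is a variant of a standard acyclicity argument; compare \cite[\S9.1]{BH98}.

\begin{lem}\label{lem:big}
If $\pd_QR$ is finite and $c=\grade I$, there is an $R$-module $B$ such that $\fm B\neq B$ and $\Tor^Q_i(B,R)=0$ for all $i>c$.
\end{lem}

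\begin{proof}
By \cite[1.2.10]{BH98} there is a prime $\fp\supseteq I$ with $\depth Q_\fp=c$. Let $B$ be a balanced big Cohen--Macaulay module over $Q/\fp$. It is an $R$-module, and $\fm B\neq B$.

Suppose that $\bigoplus_{i>c}\Tor^Q_i(B,R)$ is nonzero. Let $\fq$ be minimal among the primes at which it has nonzero localization. Then $\fq\supseteq\fp$; set $t=\height(\fq/\fp)$. Let $F$ be a finite $Q$-free resolution of $R$, and let $s$ be the largest integer with $H_s(B\otimes F)_\fq\neq0$. We have $s>c$. By minimality of $\fq$, every element of $H_s(B\otimes F)_\fq$ is annihilated by a power of $\fq$.

Choose $\mathbf x=x_1,\dots,x_t$ in $\fq$ generating an ideal of height $t$ in $Q/\fp$. This is part of a system of parameters of $Q/\fp$, so it is $B$-regular. Writing $K(\mathbf x)$ for the Koszul complex, we obtain
\[
\Tor^Q_{s+t}(B/\mathbf xB,R)_\fq
\cong H_{s+t}\bigl(K(\mathbf x)\otimes B\otimes F\bigr)_\fq
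\cong\{z\in H_s(B\otimes F)_\fq\mid\mathbf xz=0\}\neq0 .
\]
The second isomorphism follows from the maximality of $s$, by adjoining the $x_i$ one at a time. The Auslander--Buchsbaum formula now gives
\[
s+t\leq\pd_{Q_\fq}R_\fq\leq\depth Q_\fq .
\]
On the other hand, $\Ext^i_{Q_\fq}(Q_\fq/\fp Q_\fq,Q_\fq)=0$ for $i<\depth Q_\fq-t$, by Ischebeck's lemma \cite[Theorem 17.1]{Mat86}. Hence
\[
\depth Q_\fq-t\leq\grade\fp Q_\fq\leq\depth Q_\fp=c .
\]
Together these give $s\leq c$, a contradiction.
\end{proof}

\begin{lem}\label{lem:kunneth}
Let $P\to k$ be a free resolution over $R$, and let $W$ be an $R$-module. For bounded below complexes $F$ of free $R$-modules there is an isomorphism, natural in $F$,
\[
H(P\otimes_RW\otimes_RF)\cong\Tor^R(k,W)\otimes_kH(k\otimes_RF).
\]
\end{lem}

\begin{proof}
Let $P'\to W$ be a free resolution. The quasi-isomorphisms
\[
P\otimes_RW\longleftarrow P\otimes_RP'\longrightarrow k\otimes_RP'
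\]
are preserved by $-\otimes_RF$. The last complex becomes $(k\otimes_RP')\otimes_k(k\otimes_RF)$, and the K\"unneth formula applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
Fix a free resolution $P\to k$ over $R$. If $X$ is a right dg $A$-module with $IX=0$, then so is $P\otimes_RX$. For a cofree curved comodule $N=C\otimes G$, set
\[
\cH(X,N)=H\bigl((P\otimes_RX)\tw N\bigr).
\]
By Lemma \ref{lem:twist}.(1), the functor $\cH(-,N)$ takes quasi-isomorphisms to isomorphisms and short exact sequences to long exact sequences, naturally in $N$.

Take $B$ as in Lemma \ref{lem:big}, and set $X=B\otimes A$ and $W_i=H_i(X)=\Tor^Q_i(B,R)$. Lemma \ref{lem:twist}.(3) with $V=P\otimes_RB$, followed by Lemma \ref{lem:kunneth} with $F=R\otimes G$, gives a natural isomorphism
\begin{equation}\label{eq:total}
\cH(X,N)\cong\Tor^R(k,B)\otimes_kH(k\otimes G).
\end{equation}
Lemma \ref{lem:twist}.(2), followed by Lemma \ref{lem:kunneth} with $F=R\otimes N$, gives natural isomorphisms
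\begin{equation}\label{eq:layer}
\cH(\Pi^iW_i,N)\cong\Pi^i\Tor^R(k,W_i)\otimes_kH(k\otimes N).
\end{equation}

Let $X^i\subseteq X$ be the sum of the cycles of degree $i$ and the modules $X_j$ with $j>i$. Since $A$ is non-negatively graded and $A_0=Q$, these are dg $A$-submodules,
\[
X=X^0\supseteq X^1\supseteq\cdots\supseteq X^{c+1}.
\]
The projection $X^i/X^{i+1}\to\Pi^iW_i$ is a quasi-isomorphism of dg $A$-modules. So for each $i$ we have an exact sequence, natural in $N$,
\begin{equation}\label{eq:exact}
\cH(X^{i+1},N)\longrightarrow\cH(X^i,N)\longrightarrow\cH(\Pi^iW_i,N).
\end{equation}
By the choice of $B$ the complex $X^{c+1}$ is acyclic, and thus $\cH(X^{c+1},N)=0$.

Let $z_0\in\cH(X^0,N_0)$, and suppose that $z_i\in\cH(X^i,N_i)$ has been defined for some $i\leq c$. By \eqref{eq:layer} and the hypothesis, $\varphi_{i+1}$ induces zero on $\cH(\Pi^iW_i,-)$. By \eqref{eq:exact}, the element $\varphi_{i+1}(z_i)\in\cH(X^i,N_{i+1})$ is then the image of some $z_{i+1}\in\cH(X^{i+1},N_{i+1})$. After $c+1$ steps we find that $\varphi_{c+1}\cdots\varphi_1(z_0)$ is the image of $z_{c+1}$, which is zero.

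Thus the composite induces zero on $\cH(X,-)$. Since $\Tor^R_0(k,B)=B/\fm B$ is nonzero, \eqref{eq:total} shows that it induces the zero map $H(k\otimes G_0)\to H(k\otimes G_{c+1})$.
\end{proof}

\begin{cor}\label{cor:nil}
Assume that $\pd_QR$ is finite, and set $c=\grade I$.
\begin{enumerate}
\item A composite of $c+1$ morphisms of semifree dg $A$-modules, each zero on $H(k\otimes_A-)$, is zero on $H(k\otimes_Q-)$.
\item A composite of $c+1$ morphisms in the derived category of bounded below complexes of $R$-modules, each zero on $\Tor^R(k,-)$, is zero on $\Tor^Q(k,-)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply the theorem to the comodules of Example \ref{ex:dg}, and use Lemma \ref{lem:twist}.(4).

For (2), represent the morphisms by chain maps between bounded below complexes $M_j$ of free $R$-modules. Choose surjective quasi-isomorphisms $G_j\to M_j$ with $G_j$ semifree over $A$, and lift the chain maps to morphisms $G_{j-1}\to G_j$. The complex $G_j$ is a $Q$-free resolution of $M_j$. Since $G_j\to R\otimes_AG_j$ is a quasi-isomorphism, $R\otimes_AG_j$ is an $R$-free resolution of $M_j$. Hence $H(k\otimes_QG_j)=\Tor^Q(k,M_j)$ and $H(k\otimes_AG_j)=\Tor^R(k,M_j)$, compatibly with the maps, and (1) applies.
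\end{proof}

\begin{rems}
The proof of the theorem uses only the two properties of $B$ stated in Lemma \ref{lem:big}. Taking $B=k$ gives the same conclusions with $\pd_QR$ in place of $c$.
\end{rems}

The following rings show how far apart the two bounds can be. We will return to them to see that each of our results is sharp.

\begin{ex}\label{ex:running}
For $c\geq1$ and $r\geq0$, let $Q=k[[x_1,\dots,x_c,y_1,\dots,y_r]]$ and
\[
I=(x_1^2,\dots,x_c^2,\,x_cy_1,\dots,x_cy_r).
\]
The ideal $I$ has grade $c$ and is minimally generated by $c+r$ elements. The product $x_1\cdots x_c$ is a nonzero socle element of $R$, so $\pd_QR=c+r$. Here one can take $B=Q/(x_1,\dots,x_c)$.
\end{ex}

\section{Cohomological support varieties}

In this section we prove the lower bound on supports and deduce the conjecture of Briggs, Grifo, and Pollitz. Supports over a local ring are defined by passing to the completion, which preserves the complete intersection defect and the nonvanishing of finitely generated homology. We may therefore work with a minimal Cohen presentation: $R=Q/I$, with $Q$ regular and $I\subseteq\fm^2$.

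\subsection{Supports and curvature}

Let $f_1,\dots,f_n$ minimally generate $I$, and set $c=\height I=\grade I$. The \emph{complete intersection defect} of $R$ is $\cid R=n-c$. It is non-negative, and it is zero exactly when $R$ is a complete intersection. Let $E$ be the Koszul complex on $f_1,\dots,f_n$, with $\partial e_i=f_i$, and choose $A$ to contain $E$.

Set $\cS=Q[\chi_1,\dots,\chi_n]$, with $|\chi_i|=-2$, and $S=k\otimes\cS$. Let $\Gamma$ be the graded $Q$-dual of $\cS$. It is an $\cS$-module that lies in even non-negative degrees and is free of finite rank over $Q$ in each degree. If $G$ is a dg $E$-module, then on $\Gamma\otimes G$ we have
\[
\Bigl(\partial+\sum_i\chi_ie_i\Bigr)^2=\sum_if_i\chi_i .
\]
For $n=1$ and $A=E$, this is the curved comodule of Example \ref{ex:dg}, up to the sign of $\chi_1$. Reduction to $k$ removes the curvature and gives a dg $S$-module
\[
Y(G)=\Bigl(k\otimes\Gamma\otimes G,\ \partial+\sum_i\chi_ie_i\Bigr).
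\]

\begin{defn}
Let $M$ be a complex of $R$-modules with $H(M)$ finitely generated. Its \emph{cohomological support variety} $V_R(M)$ is the support of $\Ext_E(M,k)$ in the homogeneous spectrum of $S$, where $S$ acts by cohomology operators. The irrelevant maximal ideal is denoted $0$.
\end{defn}

We use the following facts from \cite{AB00,Pol19,Pol21}, which are collected in \cite[\S\S1.2, 2]{BGP25}. The graded $S$-module $\Ext_E(M,k)$ is finitely generated, and it is nonzero when $H(M)\neq0$. If $G$ is a dg $E$-module quasi-isomorphic to $M$ that is a bounded below complex of finite rank free $Q$-modules, then
\[
\Ext_E(M,k)\cong H(Y(G))^\vee
\]
as graded $S$-modules. Depending on sign conventions, this isomorphism may involve replacing all the $\chi_i$ by $-\chi_i$, which fixes every homogeneous ideal.

The irreducible components of $V_R(M)$ correspond to the minimal primes $\fp$ of the $S$-module $\Ext_E(M,k)$. These primes are homogeneous, and the component defined by $\fp$ has dimension $n-\height\fp$.

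\subsection{The realizability problem}

\begin{thm}\label{thm:support}
Let $R$ be a local ring, and let $M$ be a complex of $R$-modules with $H(M)$ nonzero and finitely generated. Every irreducible component of $V_R(M)$ has dimension at least $\cid R$.
\end{thm}

Fix a quasi-isomorphism $G\to M$, with $G$ semifree over $A$ and of finite rank over $Q$ in each degree. To apply the nilpotence theorem we need a dg $A$-module that carries the operators $\chi_i$. We obtain it by cancelling the curvature of $\Gamma\otimes G$ against the opposite curvature, supplied by a resolution of $k$. The construction is modelled on \cite{AB00}.

\begin{lem}\label{lem:Z}
There is a semifree dg $A$-module $Z$, on which $\cS$ acts by $A$-linear chain maps, with isomorphisms of dg $S$-modules
\[
k\otimes_QZ\cong\Lambda\otimes_kY(G)
\qquad\text{and}\qquad
k\otimes_AZ\cong S^\vee\otimes_kL .
\]
Here $\Lambda$ is a nonzero finite dimensional graded vector space, and $L$ is a bounded below complex of finite dimensional vector spaces.
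\end{lem}

\begin{proof}
Let $K$ be the Koszul complex over $Q$ on a minimal generating set of $\fm$. Since $f_i\in\fm^2$, there are elements $u_i\in\fm K_1$ with $\partial u_i=f_i$. The elements
\[
\theta_i=1\otimes e_i-u_i\otimes1
\]
are cycles of degree one in the graded commutative dg algebra $K\otimes A$, and $\theta_i^2=0$. They act on the dg $(K\otimes A)$-module $K\otimes G$. Set
\[
Z=\Gamma\otimes K\otimes G,\qquad\partial_Z=\partial_{K\otimes G}+\sum_i\chi_i\theta_i .
\]
The $\theta_i$ anticommute with each other and with $\partial_{K\otimes G}$, so $\partial_Z^2=0$. They commute in the graded sense with $A$, so $Z$ is a dg $A$-module. It is bounded below and free as a graded $A$-module, and $\cS$ acts on it through $\Gamma$ by $A$-linear chain maps.

Modulo $\fm$, both the differential of $K$ and the $u_i$ vanish. This gives the first isomorphism, with $\Lambda=k\otimes K$. After applying $k\otimes_A-$, the $e_i$ also act as zero. This gives the second, with $L=\Lambda\otimes_k(k\otimes_AG)$.
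\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support}]
Let $\fp$ be a minimal prime of $\Ext_E(M,k)$. We must show that $\height\fp\leq c$. Suppose not. Then $\fp$ contains a homogeneous $S$-regular sequence $g_1,\dots,g_{c+1}$. We lift these to homogeneous elements of $\cS$, denoted by the same letters.

Set $Z_0=Z$. For $j\geq1$, let $Z_j$ be the mapping cone of
\[
g_j\colon\Pi^{|g_j|}Z_{j-1}\to Z_{j-1},
\]
and let $\iota_j\colon Z_{j-1}\to Z_j$ be the inclusion. Each $Z_j$ is again a semifree dg $A$-module on which $\cS$ acts by $A$-linear chain maps. Consider the graded $S$-modules
\[
U_j=H(k\otimes_QZ_j)^\vee\qquad\text{and}\qquad U'_j=H(k\otimes_AZ_j)^\vee .
\]
Ignoring shifts, the mapping cones give exact sequences
\begin{equation}\label{eq:cone}
U_{j-1}\xrightarrow{\ g_j\ }U_{j-1}\longrightarrow U_j\xrightarrow{\ \iota_j^\vee\ }U_{j-1}\xrightarrow{\ g_j\ }U_{j-1},
\end{equation}
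and the same sequences with $U'$ in place of $U$.

By Lemma \ref{lem:Z}, $U_0$ is a finite nonempty direct sum of shifts of $\Ext_E(M,k)$. So $(U_0)_\fp$ is nonzero and has finite length over $S_\fp$. By \eqref{eq:cone}, every $(U_j)_\fp$ has finite length. The module $U_{j-1}$ depends only on $g_1,\dots,g_{j-1}$. We may therefore replace $g_1,g_2,\dots$ by powers, one after another, so that $g_j$ annihilates $(U_{j-1})_\fp$ for every $j$. The sequence remains $S$-regular. Now \eqref{eq:cone} shows that each map $(U_j)_\fp\to(U_{j-1})_\fp$ is surjective. Thus the composite $U_{c+1}\to U_0$ is nonzero, that is,
\begin{equation}\label{eq:nonzero}
H(k\otimes_Q\iota_{c+1}\cdots\iota_1)\neq0 .
\end{equation}

Again by Lemma \ref{lem:Z}, $U'_0\cong S\otimes_kH(L)^\vee$ is a free $S$-module. Assume inductively that $U'_{j-1}\cong U'_0/(g_1,\dots,g_{j-1})U'_0$, up to shift. Then $g_j$ is injective on $U'_{j-1}$. The sequence \eqref{eq:cone} for $U'$ shows that $U'_j\to U'_{j-1}$ is zero, and that $U'_j\cong U'_0/(g_1,\dots,g_j)U'_0$, up to shift. Hence $H(k\otimes_A\iota_j)=0$ for $j=1,\dots,c+1$. By Corollary \ref{cor:nil}.(1), this contradicts \eqref{eq:nonzero}.
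\end{proof}

\begin{cor}
For a local ring $R$, the following are equivalent.
\begin{enumerate}
\item $R$ is a complete intersection.
\item Every closed subset of the homogeneous spectrum of $S$ is $V_R(M)$ for some complex $M$ with finitely generated homology.
\item $V_R(M)=\{0\}$ for some complex $M$ with finitely generated homology.
\end{enumerate}
\end{cor}

\begin{proof}
That (1) implies (2) is the realizability theorem of \cite{Ber07,AI07}, and (3) is a special case of (2). If (3) holds, then $H(M)\neq0$, and Theorem \ref{thm:support} gives $\cid R=0$.
\end{proof}

\begin{ex}\label{ex:support}
Let $R$ be as in Example \ref{ex:running}, so $n=c+r$ and $\cid R=r$. Order the generators of $I$ as they are listed there. The module $M=Q/(x_1^2,\dots,x_c^2,y_1,\dots,y_r)$ is resolved over $Q$ by a Koszul complex $F$, with exterior generators $v_i$ and $w_j$ mapping to $x_i^2$ and $y_j$. This is a dg $E$-module, with $e_i$ acting as $v_i$ for $i\leq c$, and $e_{c+j}$ acting as $x_cw_j$. Thus $Y(F)^\vee$ is a direct sum of shifts of the Koszul complex over $S$ on $\chi_1,\dots,\chi_c$. So $V_R(M)$ is the linear space $\chi_1=\dots=\chi_c=0$, and its dimension is exactly $\cid R$.
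\end{ex}

\section{Koszul homology}

In this section we apply the nilpotence theorem to two other sequences of maps: the inclusions between powers of the maximal ideal, and multiplication by Koszul cycles.

\subsection{Regularity of Koszul algebras}

Here, in a departure from Section \ref{sect:notation}, $Q$ is a standard graded polynomial ring over a field $k$, and $I$ is a proper homogeneous ideal.

\begin{defn}
The algebra $R=Q/I$ is \emph{Koszul} if $\Tor^R_i(k,k)$ is concentrated in internal degree $i$ for all $i$. Its \emph{regularity} is
\[
\reg_QR=\max\{j\mid\Tor^Q_i(k,R)_{i+j}\neq0\text{ for some }i\}.
\]
\end{defn}

\begin{thm}\label{thm:koszul}
If $R=Q/I$ is a Koszul algebra, then $\reg_QR\leq\height I$. In particular, $\reg_QR$ is at most the number of generators of $I$.
\end{thm}

\begin{proof}
We first recall why $\Tor^R_i(k,R_{\geq j})$ is concentrated in degree $i+j$. This is clear for $j=0$. If it holds for $j$, then the exact sequence
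\[
\Tor^R_{i+1}(k,R_{\geq j}/R_{\geq j+1})\longrightarrow\Tor^R_i(k,R_{\geq j+1})\longrightarrow\Tor^R_i(k,R_{\geq j})
\]
and the Koszul property confine the middle term to degrees $i+j+1$ and $i+j$. It vanishes in degree $i+j$, because $R_{\geq j+1}$ lies in degrees at least $j+1$.

It follows, for degree reasons, that each inclusion $R_{\geq j+1}\to R_{\geq j}$ is zero on $\Tor^R(k,-)$. Set $c=\height I$. Localizing at the irrelevant maximal ideal changes neither $c$ nor any of the Tor modules involved. So by Corollary \ref{cor:nil}.(2), the map
\[
\Tor^Q(k,R_{\geq c+1})\longrightarrow\Tor^Q(k,R)
\]
is zero. Compute both sides with the Koszul complex on the variables. A class in $\Tor^Q_i(k,R)_{i+j}$ is represented by a cycle in $\bigwedge^iQ_1\otimes_kR_j$, so for $j\geq c+1$ it is in the image of this map, and is therefore zero. The last assertion follows from Krull's height theorem.
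\end{proof}

\subsection{Products}

\begin{thm}\label{thm:products}
Let $R$ be a local ring, let $K^R$ be the Koszul complex on a minimal generating set of its maximal ideal, and set $c=\edim R-\dim R$. Then $H_{\geq1}(K^R)^{c+1}=0$.
\end{thm}

\begin{proof}
Completion changes neither $c$ nor the algebra $H(K^R)$. So we may assume that $R=Q/I$, with $(Q,\fm,k)$ regular local and $I\subseteq\fm^2$. Then $c=\grade I$, and $\Tor^Q(k,-)=H(K^R\otimes_R-)$ on complexes of $R$-modules.

Let $z_1,\dots,z_{c+1}$ be homogeneous cycles of positive degree. They lie in $\fm K^R$, because the differential induces an injection $K^R_i/\fm K^R_i\to\fm K^R_{i-1}/\fm^2K^R_{i-1}$ for $i\geq1$. Multiplication by $z_j$ is thus a chain map between shifts of the free complex $K^R$ that is zero on $\Tor^R(k,-)$. By Corollary \ref{cor:nil}.(2), multiplication by $1\otimes z_1\cdots z_{c+1}$ is zero on $H(K^R\otimes_RK^R)$. Applying it to $1\otimes1$ shows that $1\otimes z_1\cdots z_{c+1}$ is a boundary. Its image $z_1\cdots z_{c+1}$ under the product map $K^R\otimes_RK^R\to K^R$ is then a boundary as well.
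\end{proof}

\begin{ex}
Let $R$ be as in Example \ref{ex:running}, and let $b_i\in K^R_1$ be the basis element with $\partial b_i=x_i$. The elements $z_i=x_ib_i$ are cycles. Their product $z_1\cdots z_c$ is not a boundary, since the map that kills the $y_j$ and the corresponding basis elements sends it to a nonzero cycle of top degree in the Koszul complex of $k[x_1,\dots,x_c]/(x_1^2,\dots,x_c^2)$. So $c+1$ cannot be replaced by $c$ in Theorem \ref{thm:products}, and hence not in Theorem \ref{thm:nil} or Corollary \ref{cor:nil}.

The graded algebra with the same presentation is defined by quadratic monomials, so it is Koszul \cite{Fro75}. The class of $z_1\cdots z_c$ has homological degree $c$ and internal degree $2c$. Thus the regularity is exactly $c$, and equality holds in Theorem \ref{thm:koszul} for every $c$ and $r$.
\end{ex}

\end{document}
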